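\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assump}[theorem]{Assumption}
\newcommand{\Sn}{\mathfrak S_n}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The $n^4\log n$ law for slow random walks\\ on the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}
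\maketitle

\begin{abstract}
\noindent
We exhibit two generators of the symmetric group on $n$ letters for which the
lazy random walk has relaxation time of order $n^4$ and mixing time of order
$n^4\log n$. This disproves a conjecture of Diaconis, according to which order
$n^3\log n$ steps always suffice. Both orders are the largest possible for
generating sets of bounded size that contain a transposition. Up to a
logarithm, the relaxation time is also the largest possible for those that
contain an element of bounded support. The analysis separates fast and slow
time scales within the blocks given by irreducible representations.
\end{abstract}

\leftline{\small 2020 {\it Mathematics Subject Classification.\/}
60J10 (primary), 60B15, 20C30 (secondary)}

\section{Introduction}
\label{sec_intro}

The mixing time of a shuffle is the number of repetitions needed to bring a
deck of cards close to the uniform distribution. Let $S$ be a symmetric set of
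generators of the symmetric group $\Sn$, and consider the random walk
\begin{equation}
\label{walk}
 X_t=s_tX_{t-1}\;,\qquad X_0=\id\;,
\end{equation}
where the $s_t$ are independent, equal to the identity with probability $1/2$,
and otherwise uniform on $S$. The standard example of a slow shuffle is
generated by an $n$-cycle and a transposition of two neighbours. For this
shuffle and its close variants,
\begin{equation}
\label{classical}
 \tmix\asymp n^3\log n\;.
\end{equation}
Upper bounds of this order were proved by Diaconis and Saloff-Coste~\cite{DSC},
and matching lower bounds by Wilson~\cite{Wilson}.

Diaconis conjectured that order $n^3\log n$ steps suffice for every generating
set; see~\cite{Diaconis} and the discussion in~\cite{HSZ}. Some dependence on
$|S|$ is unavoidable, since a single generator may be the only one that moves a
given card. We therefore read the conjecture in its weakest form, with $|S|$
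bounded. It is a quantitative counterpart of the conjecture that all Cayley
graphs of $\Sn$ have polynomial diameter. Helfgott and Seress~\cite{HS} proved
a quasipolynomial bound on these diameters. Babai, Beals and Seress~\cite{BBS}
proved a polynomial one when some generator moves at most $0.33\,n$ points. For
a random pair of generators, Helfgott, Seress and Zuk~\cite{HSZ} bounded the
mixing time by $n^3(\log n)^C$, which they noted roughly matches the worst
known examples. We know of no earlier generating set of bounded size for which
a mixing time of larger order than~\eqref{classical} has been established.

We show that the conjecture is false, already for two generators. The mechanism
is best seen by comparing two examples.

\begin{example}
\label{ex_one}
Arrange the cards on a ring, let $a$ rotate the ring by one place, and let
$\tau$ exchange the cards in two fixed adjacent places. The rotation preserves
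the angle between any two cards. A given card is affected by $\tau$ at rate
about $1/n$, and its angle then changes by $1/n$ of a turn. Relative angles
thus diffuse on the time scale $n^3$.
\end{example}

\begin{example}
\label{ex_two}
Arrange the cards on two rings of coprime lengths $p$ and $q$, with $p+q=n$.
Let $a$ rotate each ring by one place, and let $\tau$ exchange the cards at
angle $0$ on the two rings. If $q=p+1$, the rotation changes the angle between
two cards by at most $1/p-1/q=1/(pq)$ of a turn, while $\tau$ changes no angle
at all. Relative angles now diffuse on the time scale $n^4$.
\end{example}

Our approach resembles the analysis of symmetric metastable processes by
Berglund and Dutercq~\cite{BD}. They split the generator into blocks indexed by
the irreducible representations of its symmetry group, and eliminate the fast
motion within each block. A block can then carry a slow time scale that is
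absent from the simplest quotient of the process. Here the symmetry is the
relabelling of the cards. In Example~\ref{ex_two}, each single card relaxes in
time $O(n^2)$, and the slow eigenvalues first appear in the blocks that
describe two cards. Conversely, when $S$ contains an element of small support,
we show that no block is much slower than two cards can be.

The main results are Theorems~\ref{thm_rings}, \ref{thm_transp}
and~\ref{thm_support}. The first two show that
\begin{equation}
\label{main}
 \trel\asymp n^4\;,\qquad \tmix\asymp n^4\log n
\end{equation}
in Example~\ref{ex_two} when $p$ and $q$ are comparable. They also show that
these are the worst possible orders for generating sets of bounded size
containing a transposition. The third extends the bound on $\trel$, with the
loss of a logarithm, to sets containing an element of small support.

Several ingredients come from earlier work. Permutations whose directed graph
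on pairs of points has diameter about $n^2/4$ were constructed by Gonze et
al.~\cite{Gonze}, in connection with \v{C}ern\'y's conjecture. This is the
closest precedent we know for the geometry of Example~\ref{ex_two}, whose
slowness comes from a two-card graph of quadratic diameter. Arithmetic
relations between two cycle lengths also govern the shuffle studied
in~\cite{APW}. Our lower bound uses a second-moment argument in the spirit
of~\cite{Wilson}, and the upper bound on $\tmix$ is a path coupling~\cite{BuD}.
Producing $3$-cycles by commutators and comparing with their conjugacy class
are ideas used in~\cite{BBS,DSC,HSZ}.

Section~\ref{sec_set} fixes the setting, and Section~\ref{sec_res} states the
results, which are illustrated in Section~\ref{sec_ex}. The proofs occupy the
last three sections. Section~\ref{sec_G} deals with the facts on permutations
and representations, Section~\ref{sec_T} with eigenvalues, and
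Section~\ref{sec_M} with mixing times.

\medskip

{\it Notations:} We write $e(x)=\exp(2\pi\mathrm{i}x)$, and $\supp\sigma$ for
the set of points moved by a permutation $\sigma$. The letter $C$ denotes
positive constants which may change from line to line, and whose dependence on
parameters is shown by subscripts. We write $A\asymp B$ if $A/B$ is bounded
above and below by positive constants independent of $n$.

\section{Setting}
\label{sec_set}

\subsection{Mixing and relaxation times}

Throughout, $S=S^{-1}$ generates $\Sn$ and does not contain the identity. The
steps of~\eqref{walk} have law
\[
 \mu(\id)=\frac12\;,\qquad \mu(s)=\eta:=\frac1{2|S|}\quad\text{for }s\in S\;.
\]
We interpret $X_t(i)$ as the position of the card that started at $i$. The
transition matrix $P$ is symmetric and has nonnegative eigenvalues. Let $d(t)$
be the total variation distance between the law of $X_t$ and the uniform law,
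and set
\[
 \tmix(\eps)=\min\{t\colon d(t)\le\eps\}\;,\qquad \tmix=\tmix(1/4)\;.
\]
The \emph{relaxation time} $\trel$ is the inverse of the smallest nonzero
eigenvalue of $I-P$. Recall that $d(t)^{1/t}\to1-1/\trel$ as
$t\to\infty$~\cite[Chapter~12]{LP}.

\subsection{Following $k$ cards}

Let $\Omega_k$ be the set of $k$-tuples $\omega=(x_1,\dots,x_k)$ of distinct
positions, with the uniform probability measure and the inner product
$\langle g,h\rangle=\E[\bar gh]$. The positions of $k$ given cards form a
Markov chain on $\Omega_k$. We denote its transition operator by $P$ as well,
and its Dirichlet form by
\[
 \cE(g)=\langle g,(I-P)g\rangle
 =\frac12\sum_s\mu(s)\,\E|g(s\omega)-g(\omega)|^2\;.
\]
Every eigenvalue of this chain is an eigenvalue of the full walk.

\subsection{Representations of the symmetric group}
\label{ssec_rep}

The matrix $P$ commutes with relabellings of the cards. Its spectrum is
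therefore the union of the spectra of the operators $\sum_s\mu(s)s$ on the
irreducible unitary representations $V_\zeta$ of $\Sn$, which are indexed by
the partitions $\zeta$ of $n$. Transposing the diagram of $\zeta$ multiplies
$V_\zeta$ by the sign character, and so does not change the action of even
permutations.

\begin{definition}[Level]
The \emph{level} of $V_\zeta$ is $n$ minus the length of the longest row or
column of $\zeta$.
\end{definition}

Only the trivial and the sign representation have level $0$. We will need two
classical facts.
\begin{itemize}
\item \emph{Young's rule}~\cite{Sagan}: if the first row of $\zeta$ has length
$n-\ell$, then $V_\zeta$ occurs in the space of functions on $\Omega_\ell$.
\item \emph{The content formula:} the average of all $3$-cycles acts on
$V_\zeta$ as the scalar
\begin{equation}
\label{content}
 \chi_\zeta=\frac{3}{n(n-1)(n-2)}
 \Bigl[\sum_{(i,j)\in\zeta}(j-i)^2-\binom n2\Bigr]\;.
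\end{equation}
Indeed, the squares of the Jucys--Murphy elements add up to $\binom n2$ plus
the sum of all $3$-cycles, and the joint eigenvalues of these elements are the
contents $j-i$ of the cells~\cite{OV}.
\end{itemize}

\section{Results}
\label{sec_res}

\subsection{The two-ring shuffle}

We return to Example~\ref{ex_two}. The positions are the points $(1,x)$ with
$x\in\Z/p\Z$ and $(2,y)$ with $y\in\Z/q\Z$. The permutation $a$ adds $1$ to the
second coordinate, $\tau$ exchanges $o=(1,0)$ and $o'=(2,0)$, and
$S=\{a,a^{-1},\tau\}$.

\begin{assump}[Ring lengths]
\label{assump}
We have $n=p+q\ge8$, where $p$ and $q$ are coprime and at least $n/4$.
\end{assump}

Such lengths exist for every $n\ge8$. One can take $(n\pm1)/2$ if $n$ is odd,
$n/2\pm1$ if $n\equiv0\pmod 4$, and $n/2\pm2$ if $n\equiv2\pmod4$. The powers
of $a^q$ fix the second ring and act transitively on the first, and similarly
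for $a^p$ with the rings exchanged. Conjugates of $\tau$ thus give all
transpositions between the two rings, so that $S$ generates $\Sn$.

Choose integers $u,v$ with $uq-vp=1$, and define the \emph{angle} of a position
by
\[
 \varphi(1,x)=\frac{ux}{p}\;,\qquad\varphi(2,y)=\frac{vy}{q}\pmod 1\;.
\]
Let $r$ be the indicator function of the first ring, and put $\delta=1/(pq)$.
Then, for every position $x$,
\begin{equation}
\label{angle}
 \varphi(ax)=\varphi(x)+\frac vq+\delta\,r(x)\;,\qquad
 \varphi(\tau x)=\varphi(x)\;.
\end{equation}
For a nonzero vector $\xi\in\Z^k$ whose components add up to $0$, set
\[
 F_\xi(\omega)=e\Bigl(\sum_{j=1}^k\xi_j\varphi(x_j)\Bigr)\;,\qquad
 \kappa=\frac{2\pi^2}{3n^2pq}\;.
\]
Note that $\kappa\asymp\delta^2\asymp n^{-4}$.

\begin{prop}[Slow modes]
\label{prop_modes}
Under Assumption~\ref{assump}, for $n$ large enough in terms of $\xi$ and all
$t\ge0$,
\[
 \bigl|\langle F_\xi,P^tF_\xi\rangle-(1-\kappa|\xi|^2)^t\bigr|
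 \le\frac{C_\xi}{n}\;.
\]
\end{prop}

These are the correlations one would obtain if, up to a common rotation, the
angles of the cards were independent Brownian motions on the time scale $n^4$.

\begin{theorem}[Lower bounds for the two-ring shuffle]
\label{thm_rings}
Under Assumption~\ref{assump}, for every $\eps\in(0,1)$,
\begin{align}
\label{low_rel}
 \trel&\ge\frac{3}{4\pi^2}\,n^2pq\,\Bigl(1-\frac Cn\Bigr)\;,\\
\label{low_mix}
 \tmix(\eps)&\ge\frac{3}{8\pi^2}\,n^2pq\,(\log n-C_\eps)\;.
\end{align}
\end{theorem}

Since $pq\ge3n^2/16$, this contradicts the conjectured bound $O(n^3\log n)$.
The holding probability $1/2$ plays no special role. The same proof applies,
with other constants, to the uniform measure on $S\cup\{\id\}$.

\subsection{Generating sets containing a transposition}

\begin{theorem}[Upper bounds with a transposition]
\label{thm_transp}
If $S$ contains a transposition, then
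\[
 \trel\le\tfrac12|S|\,n^4\;,\qquad
 \tmix(\eps)\le2|S|\,n^4\,\lceil\log(n/\eps)\rceil\;.
\]
\end{theorem}

Together with Theorem~\ref{thm_rings}, this proves~\eqref{main} and determines
the worst case.

\begin{cor}[The slowest shuffles with a transposition]
Fix $K\ge3$. Among symmetric generating sets of $\Sn$ with at most $K$
elements, one of which is a transposition, the largest relaxation time has
order $n^4$, and the largest mixing time has order $n^4\log n$.
\end{cor}

\subsection{Generating sets containing an element of small support}

If the transposition is replaced by a permutation moving $k$ points, the graph
formed by its conjugates can have up to $n^k$ vertices. One might therefore
expect the worst relaxation time to have an exponent growing with $k$. This
does not happen.

\begin{theorem}[Upper bound with an element of small support]
\label{thm_support}
If $S$ contains a permutation moving $k\le\sqrt n/130$ points, then
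\[
 \trel\le C\,|S|\,k^2\,n^4\log n\;.
\]
\end{theorem}

Theorem~\ref{thm_rings} shows that the exponent $4$ cannot be lowered.

\subsection{What remains open}

Our upper bounds do not cover generating sets all of whose elements have large
support, and we do not know whether $n^4\log n$ is the worst order in general.
In the setting of Theorem~\ref{thm_support}, we only get
$\tmix\le C|S|k^2n^5(\log n)^2$, from the standard inequality
$\tmix\le\lceil\trel\log(4\,n!)\rceil$. Nor do we prove cutoff for the two-ring
shuffle. For the related shuffle by adjacent transpositions on a cycle,
see~\cite{Defant}.

\section{Examples}
\label{sec_ex}

\subsection{The case $q=p+1$}

Here we can take $u=v=1$, and $\varphi$ is the geometric angle. Let $F=F_{(1,-1)}$.
The symmetric functions on $\Omega_2$, among which is $\operatorname{Re}F$,
form the representation
\[
 V_{(n)}\oplus V_{(n-1,1)}\oplus V_{(n-2,2)}\;.
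\]
The antisymmetric ones, among which is $\operatorname{Im}F$, form
$V_{(n-1,1)}\oplus V_{(n-2,1,1)}$.

The block $V_{(n-1,1)}$ describes a single card. By Lemma~\ref{lem_res} below,
the eigenvalues of $I-P$ on it are at least $1/(6n^2)$. On the other hand, both
$\operatorname{Re}F$ and $\operatorname{Im}F$ have variance $1/2+O(1/n)$, and
Dirichlet form $O(n^{-4})$ by~\eqref{angle}. Hence $I-P$ has an eigenvalue of
size $O(n^{-4})$ on each of $V_{(n-2,2)}$ and $V_{(n-2,1,1)}$. These
representations have dimension about $n^2/2$, so the full walk has a cluster of
at least about $n^2$ slow eigenvalues. The logarithm in~\eqref{low_mix}
reflects the size of this cluster.

\subsection{A typical pair containing a transposition}

The two-ring shuffle is far from exceptional. Let $n$ be an odd prime, and
consider all pairs $(a,\tau)$ which generate $\Sn$ and in which $\tau$ is a
transposition. Transitivity leaves two possibilities.
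\begin{itemize}
\item The permutation $a$ is an $n$-cycle. Every $\tau$ then works, which gives
$n!\,(n-1)/2$ pairs.
\item The permutation $a$ has two cycles, of lengths $p<q$, and $\tau$ joins
them. The lengths are automatically coprime. There are $n!/(pq)$ choices of $a$
and $pq$ choices of $\tau$, so each of the $(n-1)/2$ values of $p$ gives $n!$
pairs.
\end{itemize}
Every pair of the second kind with $p\ge n/4$ is conjugate to the two-ring
shuffle. Thus at least a proportion $1/4-o(1)$ of all these generating pairs
have mixing time of order $n^4\log n$.

\section{Proofs -- Group theory}
\label{sec_G}

The first two lemmas show that in a representation of level $\ell$, a random
even permutation of bounded support typically displaces a unit vector by a
squared distance of order $\ell/n$. The upper bound only requires information
on single points.

\begin{lemma}
\label{lem_up}
Let $V$ be an irreducible representation of level $\ell\ge1$. Let $b$ be a
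random even permutation such that $\Prob\{b(x)\ne x\}\le\alpha$ for every point
$x$. Then
\[
 \E\|h-bh\|^2\le4\ell\alpha\,\|h\|^2\qquad\forall h\in V\;.
\]
\end{lemma}

\begin{proof}
Since $b$ is even, we may transpose the partition if necessary, and then use
Young's rule to view $h$ as a function on $\Omega_\ell$. The set of tuples moved
by $b$ is invariant under $b$, so that
\[
 \sum_\omega|h(\omega)-h(b^{-1}\omega)|^2
 \le4\sum_{\omega\colon b\omega\ne\omega}|h(\omega)|^2\;.
\]
Each $\omega$ is moved with probability at most $\ell\alpha$.
\end{proof}

\begin{lemma}
\label{lem_low}
Let $V$ be an irreducible representation of level $\ell\ge1$, and let $\gamma$
be a uniform $3$-cycle. Then
\[
 \E\|h-\gamma h\|^2\ge\frac{3\ell}{4n}\,\|h\|^2\qquad\forall h\in V\;.
\]
\end{lemma}

\begin{proof}
We may assume that $V=V_\zeta$, where the first row of $\zeta$ has length
$n-\ell$ and no column is longer. The left-hand side equals
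$2(1-\chi_\zeta)\|h\|^2$. The trivial representation has contents
$0,\dots,n-1$ and $\chi=1$. The first row of $\zeta$ has contents
$0,\dots,n-\ell-1$, and each of its other $\ell$ cells has content of modulus
at most $m=\min\{\ell,n-\ell-1\}$. By~\eqref{content} and convexity,
\[
 \frac{n^3}{3}(1-\chi_\zeta)\ge\sum_{j=n-\ell}^{n-1}j^2-\ell m^2
 \ge\ell(A^2-m^2)\;,\qquad A=n-\frac{\ell+1}2\;.
\]
We have $A\ge n/2$. Moreover $m\le\frac14\ell+\frac34(n-\ell-1)$, which gives
$A-m\ge n/4$. Hence $1-\chi_\zeta\ge3\ell/(8n)$.
\end{proof}

\begin{lemma}
\label{lem_comm}
If $\supp b\cap\supp b'=\{x\}$, then $bb'b^{-1}b'^{-1}$ is a $3$-cycle on the
points $x$, $b(x)$ and $b'(x)$.
\end{lemma}

\begin{proof}
Put $y=b(x)$ and $z=b'(x)$, and let $\sigma=(x\ y)$. The permutations $b$ and
$\sigma$ agree on $\supp b'$, so $bb'b^{-1}=\sigma b'\sigma$. Since $b'$ fixes
$y$, the commutator is $\sigma\cdot b'\sigma b'^{-1}=(x\ y)(z\ y)$.
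\end{proof}

\section{Proofs -- Estimating eigenvalues}
\label{sec_T}

\subsection{Two inequalities for symmetric chains}

In this subsection, $Q$ is a symmetric irreducible stochastic matrix on a set of
$N$ points, and $D(g)=g^{\mathsf T}(I-Q)g$ for real vectors $g$. For $T>0$, let
\[
 R_T=\bigl(I+T(I-Q)\bigr)^{-1}
 =\sum_{t\ge0}\frac1{1+T}\Bigl(\frac T{1+T}\Bigr)^tQ^t\;.
\]
This is the transition matrix of the chain run for an independent geometric
time of mean $T$.

\begin{lemma}
\label{lem_res}
Assume that all nonzero off-diagonal entries of $Q$ are at least $\eta$. Then
\begin{equation}
\label{resist}
 (g(x)-g(y))^2\le\frac{N-1}\eta\,D(g)\qquad\forall g,x,y\;.
\end{equation}
Furthermore, the nonzero eigenvalues of $I-Q$ are at least $\eta/N^2$, and all
entries of $R_T$ are within $N/(\eta T)$ of $1/N$.
\end{lemma}

\begin{proof}
The bound~\eqref{resist} is the Cauchy--Schwarz inequality along a simple path
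from $x$ to $y$. It implies $g(x)^2\le ND(g)/\eta$ whenever $g$ has zero sum,
and summing over $x$ gives the bound on eigenvalues. It also shows that the
pseudo-inverse $Z$ of $I-Q$ satisfies
\[
 Z(x,x)=\max_{g\ne0,\ \sum g=0}\frac{g(x)^2}{D(g)}\le\frac N\eta\;.
\]
The matrix with entries $R_T(x,y)-1/N$ lies between $0$ and $Z/T$ in the sense
of quadratic forms. Its entries are thus bounded in modulus by the largest
diagonal entry of $Z/T$.
\end{proof}

The next lemma is a Poincar\'e inequality for the rows of $R_T$. Its constant
does not involve the relaxation time of $Q$, which is what will allow us to work
on a large conjugacy class.

\begin{lemma}
\label{lem_poinc}
Fix a point $c$ and let $\nu=R_T(c,\cdot)$. For every real function $G$ and
every $W>0$,
\[
 \sum_{x\colon\nu(x)\ge\exp(-W)}\nu(x)\,(G(x)-G(c))^2
 \le WT\sum_{x,y}\nu(x)Q(x,y)\,(G(x)-G(y))^2\;.
\]
\end{lemma}

\begin{proof}
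The measure $\nu$ has full support. Define a flow by
\[
 \theta(x,y)=T\,Q(x,y)\max\{\nu(x)-\nu(y),0\}\;,
\]
and let $\mathrm{in}(x)$ and $\mathrm{out}(x)$ be its inflow and outflow at $x$.
The definition of $R_T$ gives
\[
 \mathrm{in}(x)+1_{\{x=c\}}=\mathrm{out}(x)+\nu(x)\;.
\]
Consider a random path started at $c$ which, when at $x$, stops or moves to $y$
with probabilities proportional to $\nu(x)$ and $\theta(x,y)$ respectively. The
function $\nu$ decreases strictly along this path. By induction over the points,
in order of decreasing $\nu$, the path visits $x$ with probability
$\mathrm{out}(x)+\nu(x)$. It therefore uses the edge $(x,y)$ with probability
$\theta(x,y)$, and its endpoint $x^*$ has law $\nu$.

Give the edge $(x,y)$ the length $l(x,y)=\log\nu(x)-\log\nu(y)>0$. If
$\nu(x^*)\ge\exp(-W)$, the path has total length at most $W$, and the
Cauchy--Schwarz inequality yields
\[
 (G(x^*)-G(c))^2\le W\sum_{(x,y)\text{ on the path}}
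 \frac{(G(x)-G(y))^2}{l(x,y)}\;.
\]
The result follows by taking expectations, since
$\theta(x,y)/l(x,y)\le TQ(x,y)\nu(x)$.
\end{proof}

\subsection{The two-ring shuffle}

We work under Assumption~\ref{assump}. The Dirichlet form on $\Omega_k$ is
\begin{equation}
\label{dirichlet}
 \cE(g)=\tfrac16\,\E|g(a\omega)-g(\omega)|^2
 +\tfrac1{12}\,\E|g(\tau\omega)-g(\omega)|^2\;.
\end{equation}
The ring on which a card lies is a fast variable, which the following lemma
allows us to average out. Write $\rho=p/n$ and $\tilde r=r-\rho$.

\begin{lemma}
\label{lem_avg}
Let $1\le j\le k$, and let $H\colon\Omega_k\to[-1,1]$ depend only on the values
$r(x_i)$ with $i\ne j$. Then for every $g\colon\Omega_k\to\mathbb C$,
\[
 \bigl|\E[\tilde r(x_j)Hg]\bigr|\le4n\,\cE(g)^{1/2}+\frac kn\,\|g\|_\infty\;.
\]
\end{lemma}

\begin{proof}
Let $\omega^0=a^{-m}\omega$, where $m=m(\omega)<n$ is the smallest nonnegative
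integer for which the $j$-th coordinate of $a^{-m}\omega$ is $o$ or $o'$. The
uniform measure is invariant under $a$. Hence, by the Cauchy--Schwarz inequality
and~\eqref{dirichlet},
\[
 \E|g(\omega)-g(\omega^0)|^2
 \le n\sum_{i=1}^n\E|g(a^{1-i}\omega)-g(a^{-i}\omega)|^2\le6n^2\,\cE(g)\;.
\]
Replacing $g(\omega)$ by $g(\omega^0)$ in $\E[\tilde r(x_j)Hg]$ thus costs at
most $\sqrt6\,n\,\cE(g)^{1/2}$.

The map $\omega\mapsto\omega^0$ preserves the ring of every coordinate. It is
$p$-to-one over $\{x_j=o\}$, where $\tilde r(x_j)=q/n$, and $q$-to-one over
$\{x_j=o'\}$, where $\tilde r(x_j)=-p/n$. Since $\tau$ exchanges these two sets,
\[
 \E[\tilde r(x_j)H(\omega)g(\omega^0)]
 =\frac{pq}n\,\E\Bigl[1_{\{x_j=o\}}
 \bigl(H(\omega)g(\omega)-H(\tau\omega)g(\tau\omega)\bigr)\Bigr]\;.
\]
When $x_j=o$, we have $H(\tau\omega)=H(\omega)$ unless another coordinate equals
$o'$. This exceptional event has probability $(k-1)/(n(n-1))$. Using
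$pq/n\le n/4$ and $\Prob\{x_j=o\}=1/n$, we bound the modulus of the right-hand
side by
\[
 \frac n4\biggl[\Bigl(\frac{12\,\cE(g)}n\Bigr)^{1/2}
 +\frac{2(k-1)}{n(n-1)}\|g\|_\infty\biggr]\;.
\]
Adding the two contributions proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_modes}]
Write $F=F_\xi$, and let
\[
 M(\omega)=\sum_j\xi_jr(x_j)=\sum_j\xi_j\tilde r(x_j)\;.
\]
By~\eqref{angle} and $\sum_j\xi_j=0$, we have
$F(a^{\pm1}\omega)=e(\pm\delta M(\omega))F(\omega)$ and
$F(\tau\omega)=F(\omega)$. Therefore
\begin{equation}
\label{potential}
 (I-P)F=UF\;,\qquad
 U=\frac23\sin^2(\pi\delta M)=\frac{2\pi^2}3\delta^2M^2+O_\xi(\delta^4)\;.
\end{equation}
In particular, $\cE(F)=\E[U]\le C_\xi\delta^2$.

Since $\tilde r^2=\rho(1-\rho)+(1-2\rho)\tilde r$, we can write
\[
 M^2-\rho(1-\rho)|\xi|^2=(1-2\rho)\sum_j\xi_j^2\,\tilde r(x_j)
 +\sum_{i\ne j}\xi_i\xi_j\,\tilde r(x_i)\tilde r(x_j)\;.
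\]
Lemma~\ref{lem_avg} applies to each term on the right. As
$\frac{2\pi^2}3\delta^2\rho(1-\rho)=\kappa$, it follows that
\begin{equation}
\label{averaged}
 \bigl|\E[(U-\kappa|\xi|^2)g]\bigr|
 \le C_\xi\delta^2\Bigl(n\,\cE(g)^{1/2}+\frac1n\Bigr)
 \qquad\text{if }\|g\|_\infty\le1\;.
\end{equation}
Take $g=\bar F\,P^tF$. Both factors are bounded by $1$, and
$\cE(P^tF)\le\cE(F)$ by the spectral theorem. Hence
$\cE(g)^{1/2}\le2\,\cE(F)^{1/2}\le C_\xi n^{-2}$, and the right-hand side
of~\eqref{averaged} is $O_\xi(\kappa/n)$.

Let $m(t)=\langle F,P^tF\rangle=\E[g]$. Since $P$ is self-adjoint,
\eqref{potential} gives
\begin{equation}
\label{recursion}
 m(t+1)=m(t)-\E[Ug]=(1-\kappa|\xi|^2)\,m(t)+O_\xi(\kappa/n)\;,
\end{equation}
uniformly in $t$. We have $m(0)=1$, and $\kappa|\xi|^2<1$ for large $n$. Summing
the geometric series of errors completes the proof.
\end{proof}

\begin{proof}[Proof of~\eqref{low_rel}]
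Let $F=F_{(1,-1)}$. Relation~\eqref{recursion} at $t=0$ shows that
$\cE(F)=2\kappa(1+O(1/n))$. Since $u$ is coprime to $p$ and $v$ is coprime to
$q$, the numbers $e(\varphi(x))$ add up to zero on each ring. Thus
$\E[F]=-1/(n-1)$, and $F$ has variance $1-(n-1)^{-2}$. The variational
characterisation of the spectral gap gives $1/\trel\le2\kappa(1+C/n)$.
\end{proof}

\subsection{Generators of small support}

We now prove Theorem~\ref{thm_support}. Since $k\ge2$, its hypothesis implies
$n\ge260^2$. On the sign representation, $I-P$ acts as a scalar which is at
least $2\eta$, because $S$ contains an odd permutation. It remains to treat an
irreducible representation $V$ of level $\ell\ge1$. Let $f\in V$ be a unit
eigenvector of $I-P$ with eigenvalue $\lambda$, so that
\begin{equation}
\label{energy}
 \sum_s\mu(s)\|f-sf\|^2=2\lambda\;.
\end{equation}
Put $G(b)=\|f-bf\|$ for $b\in\Sn$. This function is subadditive, invariant under
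inversion, and bounded by $2$.

Let $c_0\in S$ move $k$ points. As $\Sn$ has trivial centre, some $s_0\in S$ does
not commute with $c_0$. The commutator $c=c_0s_0c_0^{-1}s_0^{-1}$ is even and
moves $K$ points, where $3\le K\le2k$. By~\eqref{energy},
\begin{equation}
\label{Gc}
 G(c)^2\le32\lambda/\eta\;.
\end{equation}

Set $T=2n^4/\eta$, and let $w$ be the position of the walk~\eqref{walk} at an
independent geometric time of mean $T$. Lemma~\ref{lem_res}, applied to the
chain on $\Omega_2$, gives
\begin{equation}
\label{pairs}
 \frac12\le n(n-1)\,\Prob\{w\omega=\omega'\}\le\frac32
 \qquad\forall\omega,\omega'\in\Omega_2\;.
\end{equation}
By summation, $n\,\Prob\{w(x)=y\}\in[1/2,3/2]$ for all points $x,y$. Let $\nu$
be the law of $wcw^{-1}$ on the conjugacy class $\cC$ of $c$. Note that
$|\cC|\le n^K$.

\subsubsection*{The conjugates of $c$ almost fix $f$}

We apply Lemma~\ref{lem_poinc} to the chain on $\cC$ which moves from $b$ to
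$sbs^{-1}$ with probability $\mu(s)$. Since
$G(sbs^{-1})=\|(1-b)s^{-1}f\|$, we have
\[
 |G(sbs^{-1})-G(b)|\le\|(1-b)(s^{-1}f-f)\|\;.
\]
Under $\nu$, each point is moved with probability at most $3K/(2n)$.
Lemma~\ref{lem_up} and~\eqref{energy} thus yield
\[
 \sum_s\mu(s)\sum_b\nu(b)\,|G(sbs^{-1})-G(b)|^2\le\frac{12K\ell}n\,\lambda\;.
\]
Choose $W=(K+2)\log n$. The elements with $\nu(b)<\exp(-W)$ have total mass at
most $n^{-2}$. On the others we use $G(b)^2\le2G(c)^2+2(G(b)-G(c))^2$. Together
with~\eqref{Gc} and Lemma~\ref{lem_poinc}, this gives
\begin{equation}
\label{second}
 \Gamma:=\sum_b\nu(b)G(b)^2
 \le\frac{64\lambda}\eta+\frac{24\,WTK\ell}n\,\lambda+\frac4{n^2}\;.
\end{equation}

\subsubsection*{From conjugates of $c$ to $3$-cycles}

Fix $x_0\in\supp c$, and let $x$ be a uniform point. Given $x$, let $w_1$ and
$w_2$ be independent, each with the law of $w$ conditioned on $w(x_0)=x$. Put
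\[
 b_i=w_icw_i^{-1}\;,\qquad y_i=b_i(x)=w_i(c(x_0))\;,\qquad i=1,2\;.
\]
Let $\gamma$ be the $3$-cycle $(x\ y_1\ y_2)$ if $y_1\ne y_2$, and the identity
otherwise.

By~\eqref{pairs}, the law of each $b_i$ is at most $2\nu$. Moreover, given $x$,
the image under $w_i$ of any fixed point other than $x_0$ takes each value
different from $x$ with probability between $1/(3(n-1))$ and $3/(n-1)$. Hence
$(x,y_1,y_2)$ equals any given triple of distinct points with probability at
least
\[
 \frac1{9n(n-1)^2}\ge\frac1{10\,n(n-1)(n-2)}\;.
\]
Lemma~\ref{lem_low} therefore implies
\begin{equation}
\label{threecycles}
 \frac{3\ell}{4n}\le10\,\E[G(\gamma)^2]\;.
\end{equation}

Let $B$ be the event that the supports of $b_1$ and $b_2$ share a point other
than $x$. Outside $B$, Lemma~\ref{lem_comm} gives
$G(\gamma)\le2G(b_1)+2G(b_2)$, so that
\[
 \E[G(\gamma)^2\,1_{B^c}]\le32\,\Gamma\;.
\]
Given $x$ and either one of $w_1,w_2$, the event $B$ has probability at most
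$3K^2/(n-1)$. For any fixed point $z$, it follows that
\[
 \Prob\bigl(B\cap\{z\in\{x,y_1,y_2\}\}\bigr)
 \le\frac{3K^2}{n-1}\Bigl(\frac1n+\frac6{n-1}\Bigr)\le\frac{26K^2}{n^2}\;.
\]
We apply Lemma~\ref{lem_up} to the permutation which equals $\gamma$ on $B$ and
the identity elsewhere, and obtain $\E[G(\gamma)^2\,1_B]\le104\,\ell K^2/n^2$.

Since $K^2\le4n/130^2$, we have $1040\,\ell K^2/n^2\le\ell/(4n)$.
So~\eqref{threecycles} reduces to $\ell/(2n)\le320\,\Gamma$. We
insert~\eqref{second}, whose last term contributes
$1280/n^2\le\ell/(4n)$. This leaves
\[
 \frac1\lambda\le1280\Bigl(\frac{64\,n}{\eta\ell}+24\,WTK\Bigr)
 \le C\,|S|\,k^2n^4\log n\;.
\]
The bound does not depend on the level, which proves
Theorem~\ref{thm_support}.\qed

\section{Proofs -- Mixing times}
\label{sec_M}

\subsection{The lower bound}

We prove~\eqref{low_mix}, and may assume that $n$ is large. Define
\[
 Z(\sigma)=\Bigl|\frac1n\sum_x e\bigl(\varphi(\sigma x)-\varphi(x)\bigr)\Bigr|^2
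 \;,\qquad \beta=(1-2\kappa)^t\;.
\]
Expanding $Z$ and $Z^2$ gives averages over pairs and quadruples of positions.
The tuples with a repeated entry form a fraction $O(1/n)$ of the terms.
Proposition~\ref{prop_modes}, with $\xi=(1,-1)$ and $\xi=(1,-1,1,-1)$, thus
yields
\[
 \E[Z(X_t)]=\beta+O(1/n)\;,\qquad
 \E[Z(X_t)^2]=(1-4\kappa)^t+O(1/n)\;,
\]
uniformly in $t$. Since $(1-4\kappa)^t\le\beta^2$, the variance of $Z(X_t)$ is at
most $C/n$. Letting $t\to\infty$ shows that $Z$ has mean $O(1/n)$ under the
uniform law.

Suppose that $n\beta^2$ exceeds a sufficiently large constant. By Chebyshev's
inequality, $Z(X_t)\ge\beta/2$ with probability at least $1-C/(n\beta^2)$. By
Markov's inequality, the set $\{Z\ge\beta/2\}$ has uniform measure at most
$C/(n\beta)$. Hence
\[
 d(t)\ge1-\frac{C}{n\beta^2}\;.
\]
If $t\le(\log n-A)/(4\kappa)$, then $n\beta^2\ge\exp(A)/2$ for large $n$. We
choose $A=C_\eps$ so large that this forces $d(t)>\eps$. As
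$1/(4\kappa)=3n^2pq/(8\pi^2)$, this proves~\eqref{low_mix}, and completes the
proof of Theorem~\ref{thm_rings}.\qed

\subsection{The upper bound}

We prove Theorem~\ref{thm_transp}. Let $\tau\in S$ be a transposition, and let
$z_0=\supp\tau$. Consider two decks which differ by exchanging the cards in an
unordered pair of positions $z$. If the same step $s$ is applied to both, they
then differ by the pair $sz$.

We apply the same step to both decks, with one exception. When $z=z_0$, we apply
$\tau$ to the first deck and the identity to the second with probability $\eta$,
and we do the reverse with probability $\eta$. In either case the decks become
equal, and we keep them equal from then on. The remaining probability is used
for common steps. This is a coupling because $\mu(\tau)=\eta\le\mu(\id)$.

The discrepancy follows the chain $Q$ on the $N=\binom n2$ unordered pairs, with
an added cemetery state which is entered from $z_0$ with probability $2\eta$.
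Both the identity and $\tau$ fix $z_0$. So the transition matrix $\widetilde Q$
on the pairs is obtained from $Q$ by subtracting $2\eta$ from the diagonal entry
at $z_0$. It is symmetric and has nonnegative entries. By~\eqref{resist} and the
Cauchy--Schwarz inequality,
\begin{equation}
\label{killed}
 g(z)^2\le\frac N\eta\bigl(D(g)+2\eta\,g(z_0)^2\bigr)
 =\frac N\eta\,g^{\mathsf T}(I-\widetilde Q)g\qquad\forall g,z\;.
\end{equation}
Thus the positive definite matrix $(I-\widetilde Q)^{-1}$ has diagonal entries,
and hence all entries, at most $N/\eta$. Its row sums are the expected coupling
times, which are therefore at most $N^2/\eta\le|S|n^4/2$.

Let $\vartheta$ be the coupling time. By Markov's inequality and the Markov
property,
\[
 \Prob_z\{\vartheta>2j|S|n^4\}\le4^{-j}\qquad\forall j\in\mathbb N
\]
for every initial pair $z$. Any two decks are joined by at most $n-1$
transpositions, so the triangle inequality gives
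\begin{equation}
\label{coupling}
 d(t)\le(n-1)\max_z\Prob_z\{\vartheta>t\}\;.
\end{equation}
Taking $j=\lceil\log(n/\eps)\rceil$ proves the bound on $\tmix(\eps)$.

Finally, summing~\eqref{killed} over $z$ shows that the largest eigenvalue of
$\widetilde Q$ is at most $1-\eta/N^2$. This eigenvalue is the spectral radius,
since $\widetilde Q$ has nonnegative entries. Taking $t$-th roots
in~\eqref{coupling} and letting $t\to\infty$, we obtain
$\trel\le N^2/\eta\le|S|n^4/2$.\qed

\tableofcontents

\end{document}
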